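\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Sobolev and Schauder regularity for Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the interior second derivative estimates for the Monge-Amp\`ere equation with a rough right hand side hold for every Hessian equation $\sigma_k(D^2u)=f$, $2\le k\le n$. Let $u$ be a $k$-convex solution with affine boundary values, or with smooth boundary values in a uniformly $(k-1)$-convex domain. Then $u\in W^{2,1+\kappa}_{\rm loc}$ if $f$ lies between two positive constants, $u\in W^{2,p}_{\rm loc}$ for all finite $p$ if moreover $f$ is continuous, and $u\in C^{2,\alpha}_{\rm loc}$ if moreover $f\in C^\alpha$. The proofs use neither convexity of $u$ nor affine invariance.
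\end{abstract}

\maketitle

\section{Introduction}

Fix integers $2\le k\le n$ and a bounded open set $\Omega\subset\R^n$. This paper concerns the second derivatives of solutions to the $k$-Hessian equation
\begin{equation}\label{eq:main}
\sigma_k(D^2u)=f\qquad\text{in $\Omega$},
\end{equation}
where $f>0$ and $\sigma_k(A)$ is the $k$-th elementary symmetric function of the eigenvalues of the symmetric matrix $A$.

These equations connect the Poisson equation ($k=1$) with the Monge-Amp\`ere equation ($k=n$). They are the model for the problems of prescribing the curvatures of a hypersurface, the area measures of a convex body, or the curvature of a conformal metric.

For smooth $f$ the theory is well developed. Caffarelli, Nirenberg and Spruck solved the Dirichlet problem \cite{CNS}, and Chou and Wang proved an interior estimate of Pogorelov type \cite{CW}. For bounded $f$ there are H\"older continuous weak solutions \cite{La,T2,TW}, whose second derivatives are a priori only measures. We refer to \cite{W2} for a survey. The case $k=2$ has a large and growing literature of its own, directed at estimates that require no boundary condition; see for instance \cite{WY,SY}, and \cite{CJZ} for Lipschitz $f$.

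When $k=n$ much more is known about rough data. Caffarelli \cite{C} showed that strictly convex solutions belong to $W^{2,p}_{\rm loc}$ for all $p<\infty$ if $f$ is continuous, and to $C^{2,\alpha}_{\rm loc}$ if $f\in C^\alpha$. For $f$ merely pinched between two positive constants, De Philippis and Figalli obtained $W^{2,1}_{\rm loc}$ regularity \cite{DF1}. This was improved to $W^{2,1+\kappa}_{\rm loc}$ in \cite{DFS,S}; for the sharp exponent in the plane see \cite{LYYZ}. In \cite{DF2}, De Philippis and Figalli extended the $W^{2,1+\kappa}_{\rm loc}$ estimate to the equations of optimal transportation under the Ma-Trudinger-Wang condition. Those equations are not affinely invariant, but their sections become convex in suitable coordinates and can then be normalized by affine maps.

For $k<n$ this geometry is absent: solutions need not be convex, and the equation is not preserved by the maps that would normalize a thin set. The perturbation theory of \cite{CC} does not apply either, since \eqref{eq:main} is not uniformly elliptic. Our purpose is to prove that the $W^{2,1+\kappa}$, $W^{2,p}$ and $C^{2,\alpha}$ theorems hold nevertheless. To our knowledge, none of them was known for $3\le k\le n-1$.

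\medskip

We first fix the notion of solution. Set
\[
\Gamma:=\{A\text{ symmetric}\,:\,\sigma_1(A)>0,\dots,\sigma_k(A)>0\}.
\]
A continuous function is \emph{$k$-convex} if the Hessians of its mollifications take values in $\overline\Gamma$. By \cite{TW}, $\sigma_k$ of these Hessians then converges weakly to a measure $\mu_k[u]$. We call $u$ a \emph{weak solution} of \eqref{eq:main} if $\mu_k[u]=f\,dx$. For $k=n$ this is the definition of Alexandrov.

When $k\ge3$, no interior regularity of the above kind holds without a further assumption. Pogorelov's function
\begin{equation}\label{eq:pog}
(x_1^2+\dots+x_{k-1}^2)^{1-1/k}(1+x_k^2)
\end{equation}
solves \eqref{eq:main} near the origin with $f$ smooth and positive, and is no better than $C^{1,1-2/k}$ \cite{U1}. Also, for any $\kappa>0$, Mooney's examples in $k$ variables \cite{Mo} give solutions with $f\equiv1$ which are not in $W^{2,1+\kappa}_{\rm loc}$. We therefore impose one of the two classical boundary conditions:
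\medskip
\begin{enumerate}
\item[{\bf (B1)}] $u$ coincides on $\p\Omega$ with an affine function.
\item[{\bf (B2)}] $\p\Omega$ and $u|_{\p\Omega}$ are smooth, and $\Omega$ is uniformly $(k-1)$-convex: the first $k-1$ elementary symmetric functions of the principal curvatures of $\p\Omega$ are positive.
\end{enumerate}
\medskip
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $u\in C(\overline\Omega)$ be a $k$-convex weak solution of \eqref{eq:main} with $0<\lambda\le f\le\Lambda$, and assume {\bf (B1)} or {\bf (B2)}.
\begin{itemize}
\item[(i)] $u\in W^{2,1+\kappa}_{\rm loc}(\Omega)$ for some $\kappa=\kappa(n,k,\Lambda/\lambda)>0$, and $\kappa\to\infty$ as $\Lambda/\lambda\to1$.
\item[(ii)] If $f\in C(\overline\Omega)$, then $u\in W^{2,p}_{\rm loc}(\Omega)$ for every $p<\infty$.
\item[(iii)] If $f\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.
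\end{itemize}
\end{theorem}

Part (iii) follows from (ii), the Morrey embedding, and a purely local statement.

\begin{theorem}\label{thm:loc}
Let $0<\alpha<1$, and let $u$ be a $k$-convex weak solution of \eqref{eq:main} with $0<f\in C^\alpha_{\rm loc}(\Omega)$. If $u\in C^{1,\gamma}_{\rm loc}(\Omega)$ for some $\gamma>1-2/k$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.
\end{theorem}

By \eqref{eq:pog}, the threshold $1-2/k$ is optimal for $k\ge3$. For smooth $f$, second derivative bounds under a priori assumptions of this type are due to Urbas \cite{U2}. The dependence of $\kappa$ on $\Lambda/\lambda$ is unavoidable already for $k=n$ \cite{W1}. We do not treat the lower order terms allowed in \cite{DF2}.

Both theorems come from the concavity of $\log(\sigma_k/\sigma_1)$, which shows that two functions with comparable $\sigma_k$ and suitably close Hessians in the mean have comparable Laplacians (Lemma \ref{lem:H}). For the Sobolev estimates we compare $u$ with the solution $v$ of a penalized obstacle problem for the operator $\sigma_k/\sigma_1^\theta$. The Laplacian of $v$ is of order at most $t$, and $v$ lies strictly below $u$ wherever $\Delta u\gg t$. The set where $v$ detaches from $u$ takes the place of a covering by sections. For the Schauder estimate we compare $u$ with its mollifications, and let the radius be a variable in a maximum principle.

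Several tools are borrowed. The final integration is Gehring's \cite{Ge}, and the passage through level sets of the Hessian is modelled on \cite{DF1,DFS,S}. Lemma \ref{lem:exist} follows \cite{CNS}; for penalized Hessian equations see also \cite{JW}. Lemma \ref{lem:pog} adapts the computation of \cite{CW}, in the form given in \cite{SUW}. The concave moduli in Lemma \ref{lem:lip} and Section \ref{sec:schauder} go back to Ishii and Lions \cite{IL}. Optimizing over the radius of a mollification is an idea of Kiselman and Demailly in pluripotential theory \cite{De}.

\section{Notation and preliminary results}

We write $A:B:=\tr(AB)$, $|A|^2:=A:A$, and $T(A)$ for the derivative of $\sigma_k$ at $A$. We fix a smooth, radial, radially nonincreasing probability density $\phi$ supported in $B_1$.

The following facts can be found in \cite{CNS,T1,W2}. The set $\Gamma$ is an open convex cone, invariant under orthogonal conjugation. It contains the positive definite matrices, and $\sigma_k=0$ on $\p\Gamma$. For $A\in\Gamma$ the matrix $T(A)$ is positive definite, and the restriction of $A$ to any hyperplane has $\sigma_1,\dots,\sigma_{k-1}>0$. The functions
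\begin{equation}\label{eq:conc}
\sigma_k^{1/k}\qquad\text{and}\qquad(\sigma_k/\sigma_1)^{1/(k-1)}
\end{equation}
are concave in $\Gamma$. For smooth $v$, the rows of $T(D^2v)$ are divergence free. Finally, since $2\sigma_2(A)=\sigma_1(A)^2-|A|^2$,
\begin{equation}\label{eq:norm}
|A|\le\sigma_1(A)\qquad\forall\,A\in\overline\Gamma.
\end{equation}

Any smooth, positive, concave and $1$-homogeneous function $F$ on $\Gamma$ satisfies
\begin{equation}\label{eq:hom}
F(A+B)\ge F(A)+F(B),\qquad F'(A):B\ge F(B),\qquad F'(A):A=F(A).
\end{equation}
In particular $F'(A):B\ge0$ for $B\in\overline\Gamma$. For the second function in \eqref{eq:conc}, this gives $T(A)/\sigma_k(A)\ge I/\sigma_1(A)$.

For $\theta\in(0,1/2]$ we shall use the operator
\[
G(A):=\biggl(\frac{\sigma_k(A)}{\sigma_1(A)^\theta}\biggr)^{1/(k-\theta)}.
\]
It is a weighted geometric mean of the two functions in \eqref{eq:conc}, so it is concave and $1$-homogeneous. By the above,
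\begin{equation}\label{eq:ell}
G'(A)\ge\frac{G(A)}{2k\,\sigma_1(A)}\,I,\qquad \tr G'(A)\ge G(I)\ge\frac1n.
\end{equation}
If $A$ is diagonal with entries $\mu_1\ge\dots\ge\mu_n$, then $G'(A)$ is diagonal with entries $G^{11}\le\dots\le G^{nn}$. The formula for the second derivative of a symmetric function \cite[Theorem 5.1]{An} and concavity give, for any symmetric $Y$,
\begin{equation}\label{eq:second}
-G''(A)[Y,Y]\ge2\sum_{i\,:\,\mu_i<\mu_1}\frac{G^{ii}-G^{11}}{\mu_1-\mu_i}\,Y_{1i}^2.
\end{equation}

The next inequality is the basis of both theorems. Set $H(X):=X-1-\log X\ge0$ for $X>0$.

\begin{lemma}\label{lem:H}
For all $A,B\in\Gamma$,
\[
H\biggl(\frac{\sigma_1(A)}{\sigma_1(B)}\biggr)\le\frac{T(B):(A-B)}{\sigma_k(B)}+\log\frac{\sigma_k(B)}{\sigma_k(A)}.
\]
\end{lemma}

\begin{proof}
The function $\log\sigma_k-\log\sigma_1$ is concave, so it lies below its tangent plane at $B$. With $X:=\sigma_1(A)/\sigma_1(B)$ this reads
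\[
\log\frac{\sigma_k(A)}{\sigma_k(B)}-\log X\le\frac{T(B):(A-B)}{\sigma_k(B)}-(X-1).\qedhere
\]
\end{proof}

We need three known results on \eqref{eq:main}. The first two are from \cite{TW}, and the third is from \cite{CNS} (see also \cite{T1}).
\begin{itemize}
\item[(W1)] If continuous $k$-convex functions $u_j$ converge locally uniformly to $u$, then $\mu_k[u_j]\to\mu_k[u]$ weakly.
\item[(W2)] If $u,v\in C(\overline\Omega)$ are $k$-convex, $\mu_k[u]\ge\mu_k[v]$ in $\Omega$, and $u\le v$ on $\p\Omega$, then $u\le v$ in $\Omega$.
\item[(W3)] If $\Omega$ is smooth and uniformly $(k-1)$-convex, $f\in C^\infty(\overline\Omega)$ is positive, and $\varphi\in C^\infty(\p\Omega)$, then \eqref{eq:main} has a solution $u\in C^\infty(\overline\Omega)$ with $D^2u\in\Gamma$ and $u=\varphi$ on $\p\Omega$.
\end{itemize}

The gradient estimates of \cite{T2,CW} involve derivatives of $f$. We need one that does not.

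\begin{lemma}\label{lem:lip}
Let $u\in C^2(\overline{B_r(x_0)})$ satisfy $D^2u\in\Gamma$ and $\sigma_k(D^2u)\le\Lambda$. Then
\[
|Du(x_0)|\le18n\Bigl(r^{-1}\osc_{B_r(x_0)}u+r\Lambda^{1/k}\Bigr).
\]
\end{lemma}

\begin{proof}
By scaling we may assume that the ball is $B_1$, $\osc u\le1$ and $\Lambda\le1$. Set $K:=18n$ and
\[
\Phi(x,y):=u(x)-u(y)-K\bigl(|x-y|-\tfrac12|x-y|^2\bigr)-8|y|^2,\qquad |y|\le\tfrac12,\quad|x-y|\le\tfrac12.
\]
It suffices to prove that $\Phi\le0$. Otherwise $\Phi$ has a positive maximum, at an interior point $(x,y)$ with $x\ne y$. Let $e:=(x-y)/|x-y|$, $X:=D^2u(x)$ and $Y:=D^2u(y)$. Differentiating $\Phi$ twice in the direction $(\xi+se,\xi)$ we get
\[
X(\xi+se)\cdot(\xi+se)+Ks^2\le(Y+16I)\xi\cdot\xi\qquad\forall\,\xi\in\R^n,\ s\in\R.
\]
The choice $\xi=0$ gives $m:=-Xe\cdot e\ge K$. The choice $s=Xe\cdot\xi/m$ gives
\begin{equation}\label{eq:schur}
Y+16I\ge X':=X+\frac{Xe\otimes Xe}{m}.
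\end{equation}
Since $X'e=0$, the matrix $X'$ is invariant under the reflection across $e^\perp$. Write $Xe=-me+q$ with $q\perp e$. The average of $X$ and its reflection is $X'-m\,e\otimes e-q\otimes q/m$, and it belongs to $\Gamma$. Hence $A_0\in\Gamma$, where
\[
A_s:=X'-m\,e\otimes e+s\bigl(e\otimes e-I/n\bigr),\qquad0\le s\le m.
\]
Now $e$ is an eigenvector of $A_s$ with a negative eigenvalue $\mu$. Let $A_s'$ be the restriction of $A_s$ to $e^\perp$. As long as $A_s\in\Gamma$,
\[
\tr T(A_s)=(n-k+1)\bigl(\sigma_{k-1}(A_s')+\mu\,\sigma_{k-2}(A_s')\bigr)\le n\,\sigma_{k-1}(A'_s)=n\,T(A_s)e\cdot e.
\]
So $\sigma_k(A_s)$ is nondecreasing in $s$, and $A_s$ never reaches $\p\Gamma$. Thus $X'-(m/n)I\in\Gamma$, and $Y-2I\in\Gamma$ by \eqref{eq:schur}. By \eqref{eq:hom} this contradicts $\sigma_k(Y)\le1$.
\end{proof}

\section{$W^{2,1+\kappa}$ and $W^{2,p}$ estimates}

Parts (i) and (ii) of Theorem \ref{thm:main} follow from a single a priori estimate. We fix $\theta\in(0,1/2]$ and $R,L\ge1$, and work under the following hypotheses.
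\medskip
\begin{enumerate}
\item[{\bf (H1)}] $\U\subset B_L$ is a smooth open set. The functions $u,w,\rho\in C^\infty(\overline\U)$ and their gradients are bounded by $L$. In $\overline\U$ we have $D^2u,D^2\rho\in\Gamma$, $D^2w\in\overline\Gamma$, and $\sigma_k(D^2\rho)\ge1$.
\item[{\bf (H2)}] $\rho=0$ on $\p\U$, and $d:=w-u$ satisfies $|\rho|/L\le d\le L|\rho|$.
\item[{\bf (H3)}] There is a positive $g\in C^\infty(\overline\U)$, with $\|\log g\|_{C^2}\le L$, such that $f:=\sigma_k(D^2u)$ satisfies $|\log(f/g)|\le R\theta$.
\end{enumerate}
\medskip
Since $\Delta\rho>0$, we have $\rho<0$ in $\U$ and $D\rho\ne0$ on $\p\U$. Define
\[
\beta:=4k/\theta,\qquad b:=d^\beta\Delta u.
\]
A constant is \emph{universal} if it depends only on $n,k,\theta,R,L$, and $C$ stands for any such constant. The numbered constants $C_0,C_1,C_2$ depend only on $n,k,R$. Their independence of $\theta$ is what gives (ii).

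\begin{theorem}\label{thm:apriori}
Assume {\bf (H1)}-{\bf (H3)}. There is $C_0=C_0(n,k,R)\ge1$ such that, if $p>1$ and
\begin{equation}\label{eq:p}
\theta\,(p-1)\,C_0^{2p}\le1/2,
\end{equation}
then $\|b\|_{L^p(\U)}$ is bounded in terms of $n,k,\theta,R,L,p$ only.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and (ii)]
Extend $f$ to $\R^n$ with values in $[\lambda,\Lambda]$, continuously in case (ii), and let $f_j$ be its mollifications.

Assume {\bf (B1)}. We may suppose that $u=0$ on $\p\Omega$, so $u<0$ in $\Omega$. Regular sublevel sets of the functions $u*\phi_\e+\e|x|^2$ exhaust $\Omega$ by smooth, uniformly $(k-1)$-convex open sets $\Omega_j\subset\subset\Omega$. Let $u_j$ be given by (W3) in $\Omega_j$, with right hand side $f_j$ and zero boundary values. By (W2),
\[
(\Lambda/\lambda)^{1/k}u\le u_j\le0.
\]
Lemma \ref{lem:lip}, (W1) and (W2) then show that $u_j\to u$ locally uniformly, with locally bounded gradients. Given a small $\delta>0$, pick a regular value $-\delta_j\in(-2\delta,-\delta)$ of $u_j$. The sets $\U:=\{u_j<-\delta_j\}$ stay in a fixed compact subset of $\Omega$. So, for large $j$, $u_j$ satisfies {\bf (H1)}-{\bf (H2)} with $w:=-\delta_j$, $\rho:=\lambda^{-1/k}(u_j+\delta_j)$, and $L$ independent of $j$. Moreover $d\ge\delta$ on $\{u<-4\delta\}$.

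Assume {\bf (B2)}. Let $u_j$ and $w$ be given by (W3) in $\U:=\Omega$, with the boundary values of $u$ and right hand sides $f_j$ and $\lambda/2$ respectively. Let $\rho$ be the solution with right hand side $1$ and zero boundary values. Choose $c>0$ so small that $\sigma_k(D^2w+cD^2\rho)\le\lambda$. By \eqref{eq:hom} and (W2),
\[
w+\Lambda^{1/k}\rho\le u_j\le w+c\rho.
\]
Lemma \ref{lem:lip} with $r=\dist(x_0,\p\Omega)$ now bounds $|Du_j|$ in $\Omega$ independently of $j$. Again {\bf (H1)}-{\bf (H2)} hold with a fixed $L$, and $u_j\to u$.

In both cases, by \eqref{eq:norm}, $u\in W^{2,p}_{\rm loc}(\Omega)$ as soon as \eqref{eq:p} holds and {\bf (H3)} holds for all large $j$. For the first claim in (i), take $g:=\lambda$, $\theta:=1/2$, $R:=1+2\log(\Lambda/\lambda)$, and $p$ close to $1$. If instead $p$ is given, take $R:=1$ and then $\theta=\theta(n,k,p)$ satisfying \eqref{eq:p}. When $\Lambda/\lambda\le e^\theta$ we can use $g:=\lambda$, which completes (i). When $f$ is continuous we can use any smooth $g$ with $|\log(f/g)|\le\theta/2$, which proves (ii).
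\end{proof}

We turn to Theorem \ref{thm:apriori}. Fix a level $t\ge1$ and an auxiliary parameter $\tau\in(0,1)$. We denote by $C_*$ constants which may depend in any way on $t$ and on the objects in {\bf (H1)}-{\bf (H3)}, but not on $\tau$. By ``$\tau$ small'' we mean $\tau\le1/C_*$.

We first regularize the weight $d^\beta$. Extend $d$ by zero outside $\U$, so that $m:=d+\tau$ is $2L$-Lipschitz in $\R^n$, and set
\[
\zeta(x):=\int_{\R^n}\frac{m(y)^\beta}{(\e m(y))^n}\,\phi\Bigl(\frac{x-y}{\e m(y)}\Bigr)\,dy.
\]
The integrand vanishes unless $|m(x)-m(y)|\le2L\e\,m(y)$. So, for a small universal $\e$, the function $\zeta$ is smooth and
\begin{equation}\label{eq:zeta}
\tfrac12(d+\tau)^\beta\le\zeta\le2(d+\tau)^\beta,\qquad|D^j\zeta|\le C(d+\tau)^{\beta-j},\quad j=1,2.
\end{equation}
Define $\Psi:=\bigl(g\,(\zeta/t)^\theta\bigr)^{1/(k-\theta)}$. Since $\beta\theta\ge k$,
\begin{equation}\label{eq:Psi}
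\Psi\le C(d+\tau),\qquad|D^j\Psi|\le C\,\Psi\,(d+\tau)^{-j},\quad j=1,2.
\end{equation}
In particular $\Psi+|D\Psi|\le C$. Let $P:\R\to[0,\infty)$ be a smooth convex function which vanishes exactly on $(-\infty,0]$. Our comparison function is the solution of
\begin{equation}\label{eq:v}
\left\{
\begin{array}{ll}
G(D^2v)=\Psi+P\bigl((v-u)/\tau\bigr)&\text{in $\U$},\\
v=u&\text{on $\p\U$}.
\end{array}
\right.
\end{equation}
Write $G'=G'(D^2v)$, $G''=G''(D^2v)$, $P'=P'((v-u)/\tau)$, and $\LL h:=G':D^2h$. For any unit vector $e$,
\begin{equation}\label{eq:diff}
\begin{split}
\LL v_e&=\Psi_e+\tau^{-1}P'\,(v_e-u_e),\\
\LL v_{ee}&\ge\Psi_{ee}+\tau^{-1}P'\,(v_{ee}-u_{ee})-G''[D^2v_e,D^2v_e].
\end{split}
\end{equation}
By the first line and \eqref{eq:ell}, at an interior maximum of $v_e+n(1+\max|D\Psi|)|x|^2$ we must have $v_e<u_e$. Therefore
\begin{equation}\label{eq:grad}
\max_{\overline\U}|Dv|\le\max_{\p\U}|Dv|+C\bigl(1+\max_{\overline\U}|D\Psi|\bigr).
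\end{equation}

\begin{lemma}\label{lem:exist}
For $\tau$ small, \eqref{eq:v} has a solution $v\in C^\infty(\overline\U)$ with $D^2v\in\Gamma$. It satisfies
\begin{equation}\label{eq:upper}
v\le u+C_*\tau,\qquad\eta:=w-v\ge d/2.
\end{equation}
\end{lemma}

\begin{proof}
We use the continuity method, replacing $\Psi$ by $s\Psi+(1-s)G(D^2u)$ for $s\in[0,1]$. For $s=0$ the solution is $u$, and the linearized problem is invertible because $P'\ge0$. It is enough to bound $\|v\|_{C^2(\overline\U)}$ uniformly in $s$. Indeed $D^2v$ then stays in a compact subset of $\Gamma$, and the global $C^{2,\alpha}$ estimates for concave uniformly elliptic equations apply \cite[Chapter 17]{GT}.

At a positive maximum of $v-u$ we have $P((v-u)/\tau)\le G(D^2v)\le G(D^2u)$. Hence $v-u\le C_*\tau$ and $G(D^2v)\le C_*$ everywhere. In the layer $\{|\rho|<\sqrt\tau\}$,
\[
\Delta\bigl(2\sqrt\tau|\rho|-\rho^2\bigr)\le-2|D\rho|^2\le-1/C_*,\qquad\Delta(v-u)\ge-C_*.
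\]
So $v-u\le C_*(2\sqrt\tau|\rho|-\rho^2)$ in the layer. Thus $v-u\le C_*\sqrt\tau|\rho|$ in $\U$, and \eqref{eq:upper} follows.

In the rest of this proof, constants may also depend on $\tau$. Let $\underline v:=w+A\rho$, with $A$ so large that $D^2\underline v-I\in\Gamma$ and $G(D^2\underline v-I)\ge1+G(D^2v)$. By \eqref{eq:hom},
\begin{equation}\label{eq:barrier}
\LL(\underline v-v)\ge1+\tr G'.
\end{equation}
In particular $v\ge\underline v$. So on $\p\U$ we have $D(v-w)=a\,D\rho$ for a function $a$ with $1/(2L)\le a\le A$, and \eqref{eq:grad} bounds $|Dv|$.

Fix $x_0\in\p\U$, with unit normal $\nu$. On the tangent space, $D^2v(x_0)$ coincides with $D^2w+aD^2\rho$, a matrix which ranges in a compact subset of $\Gamma$. So the tangential second derivatives are bounded. Also $T(D^2v)\nu\cdot\nu$, which depends only on them, is bounded below by a positive constant.

Given a unit tangent vector $e$, choose a bounded antisymmetric matrix $B$ such that the field $Z:=e+B(x-x_0)$ satisfies $Z\cdot D\rho=O(|x-x_0|^2)$ on $\p\U$. Then $h:=Z\cdot D(v-w)$ is also $O(|x-x_0|^2)$ on $\p\U$. Since $G$ is invariant under rotations, $\LL h=O(1+\tr G')$. By \eqref{eq:barrier} and the maximum principle,
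\[
|h|\le A_1(v-\underline v)+A_2|x-x_0|^2\qquad\text{in $\U$},
\]
for suitable $A_1\gg A_2\gg1$. This bounds $v_{e\nu}(x_0)$. Consequently, at $x_0$,
\[
\bigl(T(D^2v)\nu\cdot\nu\bigr)v_{\nu\nu}+O(1)=\sigma_k(D^2v)=O\bigl((\Delta v)^\theta\bigr),
\]
and $v_{\nu\nu}(x_0)$ is bounded because $\theta<1$.

Finally, $\LL\Delta v$ is bounded below by \eqref{eq:diff}. So $\Delta v+A_3(\underline v-v)$ attains its maximum on $\p\U$ if $A_3$ is large, and we conclude by \eqref{eq:norm}.
\end{proof}

Next we show that $v$ detaches from $u$ where the Laplacian of $u$ is large. Set $C_1:=4e^R$ and $E:=\{b\ge C_1t\}$. This is a compact subset of $\U$, independent of $\tau$.

\begin{lemma}\label{lem:detach}
There is $\delta>0$, independent of $\tau$, such that $u-v\ge\delta$ on $E$ for $\tau$ small.
\end{lemma}

\begin{proof}
By \eqref{eq:zeta} we have $\Psi\ge\Psi_0:=\bigl(g\,(d^\beta/2t)^\theta\bigr)^{1/(k-\theta)}$. On $E$, by {\bf (H3)},
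\[
G(D^2u)^{k-\theta}=\frac f{(\Delta u)^\theta}\le g\Bigl(\frac{e^Rd^\beta}{C_1t}\Bigr)^\theta<\Psi_0^{k-\theta}.
\]
By compactness there are $a,r>0$, independent of $\tau$, such that for all $x_0\in E$ we have $B_r(x_0)\subset\subset\U$ and $G(D^2u+2aI)<\Psi_0$ in $B_r(x_0)$. As $G(D^2v)\ge\Psi_0$, the function $v-u-a|x-x_0|^2$ has no interior maximum in this ball. Hence $(v-u)(x_0)\le C_*\tau-ar^2\le-ar^2/2$.
\end{proof}

The main estimate on $v$ is the following.

\begin{lemma}\label{lem:pog}
There is a universal $t_0\ge1$ such that, if $t\ge t_0$ and $\tau$ is small, then
\[
\eta^\beta\Delta v\le3nC_1t\qquad\text{in $\U$}.
\]
\end{lemma}

\begin{proof}
Let $M:=\max\{1,\max_{\overline\U}\eta^\beta\Delta v/t\}$.

\smallskip
\emph{Step 1: lower order bounds.} We claim that
\begin{equation}\label{eq:low}
\eta\le C,\qquad\eta\le S\,d,\qquad|Dv|\le S,\qquad\text{where }S:=CM^{\theta/k}\ge L.
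\end{equation}
Choose $A$ universal with $G(2AI)>\max\Psi$. At an interior minimum of $v-A|x|^2$ we have $G(D^2v)>\Psi$, so $v>u$. Thus $v\ge u$ at a minimum point of $v-A|x|^2$ in $\overline\U$, and the first bound follows.

Now let $K\ge L$, and suppose that $v-w-K\rho$ has a negative minimum. At the minimum point we have $v<w+K\rho\le u$, so $\eta>d$ and $G(D^2v)=\Psi$. Also $D^2v\ge D^2w+KD^2\rho$ there. Hence $\Psi\ge G(D^2\rho)\ge1/C_*$, which by \eqref{eq:Psi} forces $d\ge\tau$ when $\tau$ is small. So $\zeta\le C\eta^\beta$ at this point, and
\[
K^k\le\sigma_k(D^2v)=g\,(\zeta\Delta v/t)^\theta\le CM^\theta.
\]
This proves that $\eta\le CM^{\theta/k}|\rho|$, which gives the second bound, and the third one on $\p\U$. The claim follows from \eqref{eq:grad}.

\smallskip
\emph{Step 2: the test function.} Let $a:=1/(8S^2)$. Maximize $\eta^\beta e^{a|Dv|^2/2}v_{ee}$ over $\overline\U$ and over unit vectors $e$. The maximum is attained at an interior point $x_0$. After a rotation, $e=e_1$ and $D^2v(x_0)$ is diagonal with entries $\mu_1\ge\dots\ge\mu_n$, where $\mu_1>0$. We claim that, for a large universal $A$, at $x_0$
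\begin{equation}\label{eq:alt}
\text{either}\qquad\eta^\beta\mu_1\le2C_1t\qquad\text{or}\qquad\eta\mu_1\le AS^2.
\end{equation}
Suppose that both inequalities fail. The function $\beta\log\eta+\log v_{11}+a|Dv|^2/2$ has a maximum at $x_0$. So, at this point,
\begin{equation}\label{eq:first}
q_i:=\frac{v_{11i}}{\mu_1}=-\beta\frac{\eta_i}\eta-av_i\mu_i
\end{equation}
and, setting $\Sigma:=\sum_iG^{ii}\mu_i^2$,
\begin{equation}\label{eq:max}
0\ge a\Sigma+\beta\frac{\LL\eta}\eta+\frac{\LL v_{11}}{\mu_1}+a\,Dv\cdot\LL Dv-\sum_iG^{ii}\Bigl(\beta\frac{\eta_i^2}{\eta^2}+q_i^2\Bigr).
\end{equation}
We insert \eqref{eq:diff} and look first at the terms containing $P'$. If $P'>0$ at $x_0$, then $v>u$ there. So $\eta<d$, and $x_0\notin E$ by Lemma \ref{lem:detach}. Hence $\eta^\beta u_{11}\le b<C_1t<\eta^\beta\mu_1/2$, and
\[
\frac{v_{11}-u_{11}}{\mu_1}+a\,Dv\cdot(Dv-Du)\ge\frac12-2aS^2>0.
\]
These terms can therefore be dropped.

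Write $G$ for $G(D^2v(x_0))$. We have $G\ge\Psi$, and $\LL\eta\ge-G$ by \eqref{eq:hom}. Also $\Sigma\ge G^{11}\mu_1^2\ge G\mu_1/(2kn)$ by \eqref{eq:ell}. Using \eqref{eq:Psi}, \eqref{eq:low} and $\eta\mu_1>AS^2$, we obtain for $A$ large
\[
\frac{\beta G}\eta+\frac{|\Psi_{11}|}{\mu_1}+aS|D\Psi|\le CG\Bigl(\frac1\eta+\frac{S^2}{\eta^2\mu_1}\Bigr)\le\frac{CG}\eta\le\frac{C\Sigma}{AS^2}\le\frac a4\Sigma.
\]
Let $J:=\{i:G^{ii}>4G^{11},\ \mu_i\ge-\mu_1/4\}$. By \eqref{eq:second},
\[
-\frac{G''[D^2v_1,D^2v_1]}{\mu_1}\ge\sum_{i\in J}\frac{2\mu_1(G^{ii}-G^{11})}{\mu_1-\mu_i}\,q_i^2\ge\frac65\sum_{i\in J}G^{ii}q_i^2.
\]
So \eqref{eq:max} yields
\begin{equation}\label{eq:max2}
\sum_iG^{ii}\Bigl(\beta\frac{\eta_i^2}{\eta^2}+q_i^2\Bigr)\ge\frac{3a}4\Sigma+\frac65\sum_{i\in J}G^{ii}q_i^2.
\end{equation}
For $i\in J$ we use \eqref{eq:first} to eliminate $\eta_i$. Since $\beta\ge16$ and $2a^2S^2=a/4$,
\[
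\beta\frac{\eta_i^2}{\eta^2}+q_i^2\le\Bigl(1+\frac2\beta\Bigr)q_i^2+\frac2\beta a^2S^2\mu_i^2\le\frac65q_i^2+\frac a4\mu_i^2.
\]
For $i\notin J$, either $G^{ii}\le4G^{11}$ or $|\mu_i|>\mu_1/4$. In both cases $G^{ii}\mu_1^2\le16\Sigma$. Eliminating $q_i$ and using $|D\eta|\le2S$, we get for $A$ large
\[
G^{ii}\Bigl(\beta\frac{\eta_i^2}{\eta^2}+q_i^2\Bigr)\le\frac{CS^2}{\eta^2\mu_1^2}\Sigma+\frac a4G^{ii}\mu_i^2\le\frac a{4n}\Sigma+\frac a4G^{ii}\mu_i^2.
\]
Summing over $i$ contradicts \eqref{eq:max2}. This proves \eqref{eq:alt}.

\smallskip
\emph{Step 3: conclusion.} Since $\eta\le C$ and $2\theta/k\le1/2$, the second alternative in \eqref{eq:alt} implies $\eta^\beta\mu_1\le CM^{1/2}$ at $x_0$. As $a|Dv|^2/2\le1/16$, the choice of $x_0$ gives
\[
\max_{\overline\U}\eta^\beta\Delta v\le n\,e^{1/16}\max\{2C_1t,\,CM^{1/2}\}\le t\max\{3nC_1,\,M^{1/2}\}
\]
for $t\ge t_0$ universal. Hence $M\le3nC_1$.
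\end{proof}

We can now compare the level sets of $b$.

\begin{proposition}\label{prop:level}
There is $C_0=C_0(n,k,R)\ge1$ such that
\begin{equation}\label{eq:level}
\int_{\{b>C_0t\}}b\,g\le C_0\,\theta\,t\int_{\{b>t/C_0\}}g\qquad\forall\,t\ge t_0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t\ge t_0$, let $\delta$ be as in Lemma \ref{lem:detach}, and take $\tau\le\delta/2$ small. Choose a regular value $\delta'\in(\delta/2,\delta)$ of $u-v$, and set $N:=\{u-v>\delta'\}$. Then $E\subset N\subset\subset\U$. Since $T(D^2v)$ is positive and divergence free,
\begin{equation}\label{eq:parts}
\int_NT(D^2v):D^2(u-v)=-\int_{\p N}\frac{T(D^2v)D(u-v)\cdot D(u-v)}{|D(u-v)|}\le0.
\end{equation}
Set $s:=\zeta\Delta u/t$ and $z:=\zeta\Delta v/t$. In $N$ the penalization vanishes, so $\sigma_k(D^2v)=gz^\theta$. Also $\eta>d+\tau$ in $N$, so \eqref{eq:zeta} and Lemma \ref{lem:pog} give
\[
0<z\le K:=6nC_1\qquad\text{in $N$}.
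\]
Apply Lemma \ref{lem:H} with $A=D^2u$ and $B=D^2v$, multiply by $gz^\theta$, and integrate over $N$. By \eqref{eq:parts} and {\bf (H3)},
\begin{equation}\label{eq:Xi}
\int_Ng\,\Xi\le0,\qquad\text{where}\quad\Xi:=z^\theta\bigl[H(s/z)-\theta(R+\log z)\bigr].
\end{equation}
Let $\ell:=R+\log K$. Choose $C_2\ge C_1$ so that $H(X)\ge\ell$ for $X\le e^R/C_2$, and $H(X)\ge\ell+X/2$ for $X\ge C_2/K$. Then the following hold in $N$:
\begin{itemize}
\item[-] $\Xi\ge-\theta K\ell$ at every point.
\item[-] $\Xi\ge0$ where $s\le1/C_2$. This is clear if $z\le e^{-R}$, and otherwise $s/z\le e^R/C_2$.
\item[-] $\Xi\ge z^{\theta-1}s/2\ge s/(2K)$ where $s\ge C_2$.
\end{itemize}
Hence \eqref{eq:Xi} implies
\[
\int_{N\cap\{s\ge C_2\}}s\,g\le2K^2\ell\,\theta\int_{\{s>1/C_2\}}g.
\]
By \eqref{eq:zeta}, for $\tau$ small we have $b/(2t)\le s\le2b/t+1/(2C_2)$ in $\U$. Since $E\subset N$, it follows that
\[
\{b>2C_2t\}\subset N\cap\{s\ge C_2\},\qquad\{s>1/C_2\}\subset\{b>t/(4C_2)\}.
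\]
This proves \eqref{eq:level} with $C_0:=\max\{4C_2,\,4K^2\ell\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Multiply \eqref{eq:level} by $(p-1)t^{p-2}$ and integrate over $t\ge t_0$. By Fubini's theorem,
\[
\int_\U b\,\bigl[(b/C_0)^{p-1}-t_0^{p-1}\bigr]g\le\theta\,\frac{p-1}p\,C_0^{p+1}\int_\U b^pg.
\]
All the integrals are finite because $b$ is bounded. Using \eqref{eq:p} we get
\[
\int_\U b^pg\le2(C_0t_0)^{p-1}\int_\U b\,g.
\]
Since $e^{-L}\le g\le e^L$ and $\U\subset B_L$, H\"older's inequality gives the result.
\end{proof}

\section{$C^{2,\alpha}$ estimates}\label{sec:schauder}

It remains to prove Theorem \ref{thm:loc}. The statement is local, so we may assume that $\overline{B_2}\subset\Omega$ and $\gamma<1$. In this section $C$ depends only on $n,k,\alpha,\gamma$, $\|u\|_{C^{1,\gamma}(B_2)}$ and $\|\log f\|_{C^\alpha(B_2)}$. For $|x|\le3/2$ and $0\le r\le1/4$ define
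\[
U(x,r):=\int u(x+ry)\phi(y)\,dy,\qquad Q(x,r):=\frac{\p_rU(x,r)}r\quad(r>0).
\]
The symbols $D^2U$ and $\Delta U$ refer to the variable $x$. We first show that, if $\sigma_k(D^2U)$ is close to $f$, then $Q$ varies slowly with the scale.

\begin{lemma}\label{lem:gap}
For $r>0$ we have $D^2U(x,r)\in\Gamma$ and
\[
\mathcal E(x,r):=\log\sigma_k(D^2U(x,r))-\inf_{B_r(x)}\log f\ge0.
\]
Moreover, for a dimensional constant $c_0>0$,
\begin{equation}\label{eq:gap}
|Q-c_0\Delta U|+|r\p_rQ|\le(n+1)\sqrt{2\mathcal E}\,\Delta U.
\end{equation}
\end{lemma}

\begin{proof}
Apply (W3) in $B_2$, with smooth data converging uniformly to $f$ and to $u|_{\p B_2}$. By \eqref{eq:hom} and comparison the solutions converge uniformly, and by (W1)-(W2) their limit is $u$. The assertions pass to the limit for fixed $r>0$, so we may assume that $u$ is smooth and $D^2u\in\Gamma$.

The matrix $D^2U$ is the mean of $D^2u(x+ry)$ with respect to $\phi\,dy$, so it lies in $\Gamma$. Let $X(y):=\Delta u(x+ry)/\Delta U$, so that $\int X\phi=1$. We average Lemma \ref{lem:H} with $A=D^2u(x+ry)$ and $B=D^2U$, and apply Pinsker's inequality to the probability densities $\phi$ and $X\phi$:
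\[
\mathcal E\ge\int H(X)\,\phi=-\int\phi\log X\ge\frac12\Bigl(\int|X-1|\,\phi\Bigr)^2.
\]
Let $\chi$ be the radial function supported in $B_1$ with $D\chi=-y\phi$. Since $\phi$ is radially nonincreasing, $0\le\chi\le\phi$. The function $\chi_1:=-{\rm div}(y\chi)=|y|^2\phi-n\chi$ has zero integral and satisfies $|\chi_1|\le n\phi$. Integrating by parts,
\[
Q=\int\Delta u(x+ry)\,\chi\,dy,\qquad r\p_rQ=\int\Delta u(x+ry)\,\chi_1\,dy.
\]
With $c_0:=\int\chi$ we thus have $Q-c_0\Delta U=\Delta U\int(X-1)\chi$ and $r\p_rQ=\Delta U\int(X-1)\chi_1$, and \eqref{eq:gap} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
\emph{Step 1: $u\in C^{1,1}$.} Since $u\in C^{1,\gamma}$ and $\phi$ is radial,
\begin{equation}\label{eq:moll}
|U-u|\le Cr^{1+\gamma},\qquad|D^2U|\le Cr^{\gamma-1}.
\end{equation}
Because $\gamma>1-2/k$, we can fix $q\ge4$ so large that
\[
\nu:=(1+\gamma)(1-2/q)-(k-1)(1-\gamma)>0.
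\]
Let $\mu:=\min\{\alpha,\nu\}/4$ and $\omega(r):=\int_0^rs(2-s^\mu)\,ds$, so that $r^2/2\le\omega(r)\le r^2$. Given $x_0\in B_1$, consider
\[
\Phi(x,r):=U(x,r)-u(x)-M\omega(r)-|x-x_0|^q,\qquad|x-x_0|\le\tfrac12,\quad0\le r\le\tfrac14.
\]
We claim that $\Phi\le0$ if $M$ is large, independently of $x_0$. Suppose instead that $\Phi$ has a positive maximum at $(x,r)$. Then $r>0$, and by \eqref{eq:moll}
\begin{equation}\label{eq:small}
r^{1-\gamma}\le C/M,\qquad|x-x_0|^q\le Cr^{1+\gamma}.
\end{equation}
So the maximum is interior when $M$ is large. Since $\p_r\Phi=r\bigl(Q-M(2-r^\mu)\bigr)$, maximality in $r$ gives
\begin{equation}\label{eq:r}
Q=M(2-r^\mu)>0,\qquad r\p_rQ\le-M\mu r^\mu\le-\frac\mu2r^\mu Q.
\end{equation}

By maximality in $x$, the function $h:=U(\cdot,r)-|\cdot-x_0|^q$ touches $u$ from below at $x$, up to an additive constant. If $D^2h(x)\in\Gamma$, then $\sigma_k(D^2h(x))\le f(x)$: otherwise (W2) would fail for $h-\e|\cdot-x|^2+{\rm const}$ and $u$ in a small ball around $x$. By \eqref{eq:small},
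\[
D^2h(x)\ge D^2U-s_0I,\qquad s_0:=Cr^{(1+\gamma)(1-2/q)}.
\]
Consider the segment $\{D^2U-sI:0\le s\le s_0\}$. Either it meets $\p\Gamma$, where $\sigma_k=0$, or it lies in $\Gamma$, in which case $\sigma_k(D^2U-s_0I)\le f(x)$. In both cases $\sigma_k\le f(x)$ at some point of the segment. So, by \eqref{eq:moll},
\[
\sigma_k(D^2U)\le f(x)+Cs_0\,r^{(k-1)(\gamma-1)}\le f(x)+Cr^\nu.
\]
It follows that $\mathcal E(x,r)\le C(r^\nu+r^\alpha)\le Cr^{4\mu}$. For $r$ small, Lemma \ref{lem:gap} gives first $Q\ge c_0\Delta U/2$, and then
\[
|r\p_rQ|\le Cr^{2\mu}Q.
\]
Together with \eqref{eq:r} this yields $r^\mu\ge1/C$, which contradicts \eqref{eq:small} for $M$ large. The claim is proved.

Taking $x=x_0$ we obtain $U(\cdot,r)-u\le Mr^2$ in $B_1$. As $r\to0$, the quotient $(U-u)/r^2$ converges to $c_0\Delta u/2$ in the sense of distributions. So $\Delta u\le C$ in $B_1$, and \eqref{eq:norm}, applied to the mollifications, gives $\|D^2u\|_{L^\infty(B_1)}\le C$.

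\smallskip
\emph{Step 2: $u\in C^{2,\alpha}$.} By Step 1 and (W1), the equation holds almost everywhere in $B_1$, and $D^2u$ takes values in a compact convex set $\mathcal K\subset\Gamma$. Let $F:=\sigma_k^{1/k}$. The operator
\[
\widetilde F(A):=\min_{B\in\mathcal K}F'(B):A
\]
is concave and uniformly elliptic, and by \eqref{eq:hom} it equals $F$ on $\mathcal K$. Thus $u$ is a $W^{2,\infty}$ solution, hence a viscosity solution, of $\widetilde F(D^2u)=f^{1/k}$. By the Evans-Krylov theorem and Caffarelli's Schauder estimate \cite[Chapters 6 and 8]{CC}, $u\in C^{2,\alpha'}_{\rm loc}(B_1)$ for some $\alpha'\in(0,\alpha)$.

Finally, for small $\xi\in\R^n$, the function $u(\cdot+\xi)-u$ solves in $B_{3/4}$ a linear, uniformly elliptic equation with $C^{\alpha'}$ coefficients. Its right hand side $f^{1/k}(\cdot+\xi)-f^{1/k}$ has $C^{\alpha'}$ norm at most $C|\xi|^{\alpha-\alpha'}$. By the linear Schauder estimate, $D^2u(\cdot+\xi)-D^2u$ obeys the same bound in $B_{1/2}$. Hence
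\[
|D^2u(x+\xi)-2D^2u(x)+D^2u(x-\xi)|\le C|\xi|^\alpha\qquad\forall\,x\in B_{1/4}.
\]
Since $\alpha<1$, this implies $D^2u\in C^\alpha_{\rm loc}(B_{1/4})$, as desired.
\end{proof}

\end{document}
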